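\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amssymb,hyperref}
\def\R{\mathbb{R}}\def\C{\mathbb{C}}\def\B{\mathbb{B}}\def\Z{\mathbb{Z}}\def\Sp{\mathbb{S}}
\def\cS{\mathcal{S}}\def\cA{\mathcal{A}}\def\cR{\mathcal{R}}\def\cT{\mathcal{T}}
\def\cE{\mathcal{E}}\def\cL{\mathcal{L}}\def\cV{\mathcal{V}}\def\cP{\mathcal{P}}
\def\la{\langle}\def\ra{\rangle}
\def\re{\operatorname{Re}}\def\im{\operatorname{Im}}\def\tr{\operatorname{tr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\bf\LARGE Embedded free boundary minimal annuli\\[0.3cm] and M\"obius bands in arbitrary codimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
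\end{center}

\footnote[0]{\emph{Keywords}: free boundary minimal surfaces, critical catenoid, critical M\"obius band, spherical curvature lines, period map.}

\begin{quote}
{\small\noindent{\bf Abstract}\hspace*{0.1cm}
We prove that, in the unit ball $\B^n$ of any dimension, the critical catenoid is the only embedded free boundary minimal annulus, and the critical M\"obius band is the only embedded free boundary minimal M\"obius band. The first statement was known only for $n=3$, where it is the recently solved conjecture of Fraser and Li.}
\end{quote}

\section{Introduction and statement of the results}

\subsection{Historical introduction}

Uniqueness theorems for minimal surfaces tend to fail when the codimension grows. Brendle \cite{B} proved Lawson's conjecture that the Clifford torus is the only embedded minimal torus in $\Sp^3$, but the equilateral flat torus is minimally embedded in $\Sp^5$.

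Free boundary minimal surfaces in the unit ball $\B^n$, i.e., compact minimal surfaces that meet $\partial\B^n$ orthogonally along their boundary, are in some respects more rigid. Nitsche \cite{Nit} showed in 1985 that free boundary minimal disks in $\B^3$ are flat, and Fraser and Schoen \cite{FS1} proved that this remains true in every $\B^n$.

The next topological types are the annulus and the M\"obius band. Each has a distinguished example. Up to a dilation, the \emph{critical catenoid} in $\B^3$ and the \emph{critical M\"obius band} in $\B^4$ are
\begin{align}
&(\cosh y\,e^{ix},\,y), && |y|\le T,\quad T\tanh T=1,\label{cat}\\
&(\cosh 2y\,e^{2ix},\,2\sinh y\,e^{ix}), && |y|\le T,\quad 2\tanh 2T=\coth T.\label{mob}
\end{align}
Fraser and Li \cite{FL} conjectured that \eqref{cat} is the only embedded free boundary minimal annulus in $\B^3$. This was proved in 2026 by Chodosh--Gianocca \cite{CG} and, independently, by Parise--Zhu \cite{PZ}; see \cite{Spin} for a later proof. Toro \cite{To} showed that $\B^3$ contains no free boundary minimal M\"obius band.

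For $n\ge4$, the uniqueness of \eqref{cat} and \eqref{mob} has been obtained under additional hypotheses. Fraser and Schoen \cite{FS2} proved it when the coordinate functions are first Steklov eigenfunctions. McGrath \cite{Mc} treated embedded annuli that are symmetric in all coordinate hyperplanes. Fraser and Sargent \cite{FSa} classified the $\Sp^1$-invariant examples, which include infinitely many immersed annuli and M\"obius bands in $\B^4$. To our knowledge, the general embedded problem was open for every $n\geq 4$. The difficulty is that embeddedness is hard to exploit there: the surface does not separate the ball, and for $n\ge5$ a generic immersion is embedded.

In codimension one, non-rotational annuli have been constructed from Wente's overdetermined system for surfaces with spherical curvature lines \cite{W}. This was done by Fern\'andez, Hauswirth and Mira \cite{FHM} for minimal surfaces in $\B^3$, and by Cerezo, Fern\'andez and Mira \cite{CFM} for constant mean curvature surfaces in balls of $\Sp^3$ and $\mathbb{H}^3$. These annuli have a central planar geodesic, and a \emph{period map} $\Theta$ measures its turning between consecutive vertices. The embedded examples of \cite{CFM} are found on the level sets $|\Theta|=1/m$, $m\ge2$.

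\subsection{Main results}

We use this description of embeddedness, through the period of a central planar curve, to prove uniqueness in every codimension.

\begin{theorem}\label{th:1}
Let $\Sigma$ be a compact free boundary minimal surface embedded in $\B^n$, $n\ge3$.
\begin{enumerate}
\item If $\Sigma$ is an annulus, it is congruent to the critical catenoid.
\item If $\Sigma$ is a M\"obius band, then $n\ge4$ and $\Sigma$ is congruent to the critical M\"obius band.
\end{enumerate}
\end{theorem}

Together with \cite{FS1}, this shows that Euclidean balls contain exactly three connected embedded free boundary minimal surfaces of non-negative Euler characteristic, up to congruence.

Only one curve needs to be embedded. A compact annulus is conformally a flat cylinder, and we call its middle circle the \emph{core}. The core of a M\"obius band is the projection of the core of its orientable double cover.

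\begin{theorem}\label{th:2}
Any free boundary minimal immersion of an annulus or a M\"obius band into $\B^n$ that is injective on the core is congruent to \eqref{cat} or \eqref{mob}, respectively.
\end{theorem}

The examples in \cite{FHM,FSa} show that the injectivity hypothesis cannot be dropped. The case $n=3$ of Theorem \ref{th:1} is not new, but our proof covers it and does not use \cite{CG,PZ}.

\subsection{Organization of the paper and sketch of the proof}

In \cite{CFM,FHM}, the planar central curve and Wente's system are imposed in order to produce examples. Here we show that they are forced, and then that the period map misses the values $1/m$.

Section \ref{sec:pre} contains the notation and a division lemma for entire functions, which is proved in the Appendix.

In Section \ref{sec:codim} we attach to the surface a linear system with a spectral parameter. Each boundary curve defines a real structure on its solutions, and an orthogonal matrix $B$ compares the two. The minors of $B-I$ have so many zeros that the surface must lie in $\R^3$, or be the real part of a null curve in a quadric of $\C^4$.

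In Section \ref{sec:hill} we pass to a Hill equation. A second count of zeros shows that the image of the core is planar. In Section \ref{sec:wente}, a third count shows that if this curve is simple, the surface is rotational or has the elliptic data of Wente's system.

In Section \ref{sec:period} we prove that $\Theta>1/2$ in the elliptic case. The theorems follow in Section \ref{sec:proof}.

Several tools come from elsewhere. Encoding a boundary condition by a reflection matrix is Sklyanin's idea \cite{Sk}. Kilian and Smith \cite{KS} used it to prove that free boundary constant mean curvature annuli are of finite type; see also \cite{CFM2} for Serrin's problem. The system \eqref{spinor} is the deformation of null curves of Bryant and Umehara--Yamada, see \cite{UY}. Hill operators were applied to uniqueness problems for minimal surfaces by Meeks, P\'erez and Ros \cite{MPR}. The passage from a polynomial in the spectral parameter to an elliptic potential is classical, cf.\ \cite{Ho}.

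\subsection{Open problems}

We do not know whether Theorem \ref{th:1} has an analogue in geodesic balls of $\Sp^n_+$ and $\mathbb{H}^n$ for $n\ge4$. It would also be interesting to find the exact range of the period map in $\B^4$, since its rational values should give non-rotational immersed M\"obius bands.

\section{Preliminaries}\label{sec:pre}

All maps are smooth up to the boundary, and $\la\,,\ra$ denotes the complex bilinear extension of the Euclidean product. Let $\cS=\{z=x+iy:|y|\le T\}$, with boundary lines $\partial_\pm=\{y=\pm T\}$. A free boundary minimal annulus is given by a conformal harmonic immersion $X:\cS\to\R^n$ with $X(z+L)=X(z)$ and
\begin{equation}\label{fb}
|X|=1,\qquad X_y=\pm\rho X\qquad\text{on }\partial_\pm,
\end{equation}
where $\rho:=|X_x|=|X_y|$. Its core is $\{y=0\}$. A M\"obius band is described by its double cover, which satisfies in addition
\begin{equation}\label{deck}
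X(\bar z+L/2)=X(z).
\end{equation}

The map $\Phi:=X_x-iX_y$ is holomorphic, and $\la\Phi,\Phi\ra=0$. If $\la\Phi,e\ra\equiv0$ for some $e\in\R^n$, then $\la X,e\ra$ is constant, and it vanishes by \eqref{fb}. So, after decreasing $n$, we may assume that
\begin{equation}\label{full}
\la\Phi,e\ra\not\equiv0\quad\text{for every } e\in\R^n\setminus\{0\}.
\end{equation}
The next lemma uses the quartic differential of \cite{FS1}.

\begin{lemma}\label{lem:hopf}
$\la\Phi',\Phi'\ra$ is a positive constant.
\end{lemma}
\begin{proof}
Along $\partial_\pm$, let $s$ be the arclength and ${\bf t}=X_s$. Write ${\bf t}_s=-X+{\bf k}$, so that ${\bf k}\perp X,{\bf t}$. Then
\begin{equation}\label{bdry}
\Phi=\rho({\bf t}\mp iX),\qquad \Phi'=(\rho_x/\rho\mp i\rho)\Phi+\rho^2{\bf k},\qquad\la\Phi',\Phi'\ra=\rho^4|{\bf k}|^2.
\end{equation}
A periodic holomorphic function with real boundary values is constant. If this constant were zero, $\Phi\wedge\Phi'$ would vanish on $\partial_\pm$, hence on $\cS$, and the annulus would be flat. This contradicts Gauss--Bonnet, since the boundary has geodesic curvature $1$.
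\end{proof}

We rescale $z$ so that $\la\Phi',\Phi'\ra=1$. Differentiating, we get
\begin{equation}\label{gram}
\la\Phi,\Phi'\ra=\la\Phi',\Phi''\ra=\la\Phi,\Phi'''\ra=0,\qquad\la\Phi,\Phi''\ra=-1.
\end{equation}
So $\Phi,\Phi',\Phi''$ have Gram determinant $-1$, and $n\ge3$.

\begin{remark}\label{rem:toro}
\emph{If $n=3$, then $\det(\Phi,\Phi',\Phi'')\equiv\pm i$, while \eqref{deck} would make this constant real. Thus $n\ge4$ for M\"obius bands, as proved in \cite{To}.}
\end{remark}

We say that a strictly increasing sequence $(\nu_j)_{j\ge1}$ has \emph{offset} $\theta\ge0$ if, for some $C>0$,
$$j/C\le\nu_j\le\frac{\pi}{2T}(j+\theta)+C/j\qquad\text{for all } j.$$

\begin{lemma}\label{lem:div}
Let $(\nu_j)$ have offset $\theta$, and put $\Pi(\nu)=\prod_j(1-\nu^2/\nu_j^2)$. Let $F(\nu)$ be an even entire function.
\begin{enumerate}
\item If $F=O(|\nu|^de^{2T|\im\nu|})$ and $F/\Pi$ is entire, then $F/\Pi$ is a polynomial of degree at most $d+1+2\theta$.
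\item If $F=O(|\nu|^de^{4T(|\re\nu|+|\im\nu|)})$ and $F(\nu)/(\Pi(\nu)\Pi(i\nu))^2$ is entire, then this quotient is a polynomial of degree at most $d+4(1+2\theta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
See Appendix \ref{app}.
\end{proof}

\section{Reduction of the codimension}\label{sec:codim}

\subsection{The boundary involutions}

Write $\C^{n+1}=\C e_0\oplus\C^n$ and $W=w_0e_0+w$. For $a\in\C^n$, let $\cA_a$ be the skew-symmetric map $\cA_aW=w_0a-\la a,w\ra e_0$. Given $\zeta\in\C$, let $V_\zeta$ be the space of holomorphic solutions on $\cS$ of
\begin{equation}\label{vec}
W'=\zeta\cA_\Phi W.
\end{equation}
The product of two solutions is constant, and it is preserved by the monodromy $MW=W(\cdot+L)$. Let $J$ be the reflection in $e_0^\perp$; it anticommutes with every $\cA_a$. Along $\partial_\pm$ we define
$$v=e_0+\zeta X,\qquad \cR=I-\frac{2\,vv^t}{1+\zeta^2}\qquad(\zeta\ne\pm i),$$
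so that $\cR$ is the reflection in $v^\perp$.

\begin{lemma}
If $W\in V_{\bar\zeta}$, then $\cR\overline W$ is the restriction to $\partial_\pm$ of an element $\sigma_\pm W\in V_\zeta$.
\end{lemma}
\begin{proof}
We have $v_x=\zeta X_x=\zeta\cA_{X_x}v$, and so $\cR_x=\zeta[\cA_{X_x},\cR]$. The map $\cA_X$ generates the rotations of a plane that contains $v$, so it anticommutes with $\cR$. By \eqref{fb}, so does $\cA_{X_y}$. Hence $\cR_x=\zeta(\cA_\Phi\cR-\cR\cA_{\bar\Phi})$, which gives $(\cR\overline W)_x=\zeta\cA_\Phi\cR\overline W$.
\end{proof}

The maps $\sigma_\pm$ are antilinear, commute with $M$, and satisfy $\sigma_\pm^2=1$. We set
$$B:=\sigma_+\sigma_-:V_\zeta\to V_\zeta.$$
Let $B(z,\zeta)$ be its matrix when solutions are identified with their values at $z$. Let $\cT_{ba}(\zeta)$ denote the transport matrix of \eqref{vec} from $a$ to $b$, and put $\widetilde\cT(\zeta)=\overline{\cT(\bar\zeta)}$. If $p\in\partial_+$ and $q\in\partial_-$ are the ends of the vertical segment through $z$, then
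\begin{equation}\label{B}
B(z,\zeta)=\cT_{zp}\,\cR(p)\,\widetilde\cT_{pq}\,\cR(q)\,\cT_{qz}.
\end{equation}
In particular, $B(z,\zeta)\in SO(n+1,\C)$ and
\begin{equation}\label{parity}
B(z,-\zeta)=JB(z,\zeta)J.
\end{equation}

\begin{lemma}\label{lem:growth}
Fix $z\in\cS$ and write $\zeta=\nu^2$.
\begin{enumerate}
\item $B(z,\zeta)=I+O(\zeta^2)$ as $\zeta\to0$.
\item If $D(\zeta)$ is a minor of $B(z,\zeta)-I$, of any size, then $(1+\zeta^2)^2D$ is entire, and $D=O(|\nu|^2e^{4T(|\re\nu|+|\im\nu|)})$ as $|\nu|\to\infty$.
\item $\tr M=e^{\nu L}(1+O(1/\nu))$ as $\nu\to+\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $G$ be a primitive of $\Phi$ with $\re G=X$. Modulo $\zeta^2$, we have $\cT_{ba}=I+\zeta\cA_{G(b)-G(a)}$ and $\cR=(I+2\zeta\cA_X)J$. So $B=I+\zeta\cA_a+O(\zeta^2)$, where
$$a=-G(p)+2X(p)-\big(\bar G(p)-\bar G(q)\big)-2X(q)+G(q)=0.$$
This proves (1).

It suffices to prove (2) for the minors of $B$. As $\cR-I$ has rank one, each exterior power $\Lambda^k\cR$ has at most simple poles at $\zeta=\pm i$. This gives the first claim.

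For the bound, take a holomorphic orthonormal frame $Y_1,\dots,Y_{n-3}$ of $\{\Phi,\Phi',\Phi''\}^\perp$ over $\cS$, parallel for the induced connection. Then $Y_j'$ is orthogonal to $\Phi$, $\Phi'$ and all $Y_l$, so it is a multiple of $\Phi$. By \eqref{gram}, $\Phi'''$ is a combination of $\Phi$, $\Phi'$ and the $Y_j$. Introduce coordinates $u=S(z,\nu)W$ by
$$u_0=w_0,\quad u_1=-\nu\la\Phi,w\ra,\quad u_2=-\la\Phi',w\ra,\quad u_3=-\nu^{-1}\la\Phi'',w\ra,\quad u_{3+j}=\la Y_j,w\ra.$$
Then \eqref{vec} becomes
\begin{equation}\label{scaled}
u'=(\nu A_0+O(1/\nu))u,\qquad A_0u=(u_1,u_2,u_3,u_0,0,\dots,0).
\end{equation}
The matrix $A_0$ is normal, and its non-zero eigenvalues $\pm1,\pm i$ are simple. By Gronwall's inequality, every exterior power of the transport matrix of \eqref{scaled} along a vertical segment of length $h$ is $O(e^{h(|\re\nu|+|\im\nu|)})$.

We claim that $S\cR\widetilde S^{-1}$ is bounded at $p$ and $q$, where $\widetilde S$ is defined like $S$ from the conjugate frame. We have $S=\Delta S(z,1)$, with $\Delta={\rm diag}(1,\nu,1,\nu^{-1},1,\dots,1)$. Also $\cR=\cR_\infty+O(\nu^{-2})$, where $\cR_\infty$ is the reflection in $X^\perp$, and the remainder stays bounded under conjugation by $\Delta$. By \eqref{bdry}, $\cR_\infty$ interchanges $\Phi$ and $\bar\Phi$. So, in $S(z,1)\cR_\infty\widetilde S(z,1)^{-1}$, the row of $u_1$ and the column of $u_3$ vanish off the diagonal. These are the only entries that grow under conjugation by $\Delta$, and the claim follows. By complex conjugation, $\widetilde S\cR S^{-1}$ is bounded too.

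The segments in \eqref{B} have total length $4T$. Hence $\Lambda^k(SBS^{-1})=O(e^{4T(|\re\nu|+|\im\nu|)})$. Since $\Lambda^kS^{\pm1}=O(|\nu|)$, we obtain (2).

Finally, for $\nu>0$ the transport matrix of \eqref{scaled} from $0$ to $L$ is $e^{\nu LA_0}+O(e^{\nu L}/\nu)$. The matrix $S(0,\nu)S(L,\nu)^{-1}$ is independent of $\nu$ and block diagonal, with the identity as its first $4\times4$ block. This gives (3).
\end{proof}

\subsection{Zeros on the real axis}

\begin{lemma}\label{lem:zeros}
On some interval $(\zeta_*,\infty)$, $\zeta_*\geq0$, there are a real analytic function $\vartheta$ and a real analytic $B$-invariant splitting $V_\zeta=P\oplus P^\perp$, with $\dim P=2$ and $B|_P={\rm diag}(e^{-2i\vartheta},e^{2i\vartheta})$. Moreover, $\vartheta(\nu_j^2)=j\pi$ for a sequence $(\nu_j)$ of offset $1$.
\end{lemma}
\begin{proof}
Let $\zeta>0$. A solution is fixed by $\sigma_\pm$ when $W=a+ibv$ along $\partial_\pm$, with $a\perp v$ real and $b=\im w_0$. Then $\la W,W\ra=|a|^2-(1+\zeta^2)b^2$, so the fixed space is Lorentzian. The projection of $e_0$ on $v^\perp$ has length $\zeta/\sqrt{1+\zeta^2}$. Hence a non-zero fixed solution with $\la W,W\ra\le0$ satisfies
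\begin{equation}\label{cone}
\im w_0\ne0,\qquad|\re w_0|\le\zeta\,|\im w_0|\qquad\text{along }\partial_\pm.
\end{equation}
In particular, $M$ acts on both fixed spaces as a Lorentz transformation that preserves the time orientation.

Let $e^{\ell(\zeta)}$ be the spectral radius of $M$. The function $\ell\ge0$ is continuous, with $\ell(0)=0$. When $\ell>0$, the eigenvalues $e^{\pm\ell}$ are simple and have null eigenlines, and all other eigenvalues have modulus one. So Lemma \ref{lem:growth} gives $\ell=\nu L+O(1/\nu)$. Let $(\zeta_*,\infty)$ be the unbounded component of $\{\zeta>0:\ell>0\}$, and let $P$ be the sum of the two eigenlines. Both lines, and $P^\perp$, are $B$-invariant and depend analytically on $\zeta$.

The eigenline of $e^\ell$ contains vectors $W_\pm$ fixed by $\sigma_\pm$. We choose them so that the $e_0$-component of $W_\pm$ has argument $\alpha_\pm(x)\in(0,\pi)$ along $\partial_\pm$. By \eqref{cone}, $|\alpha_\pm-\pi/2|\le\arctan\zeta$.

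Let $w_0$ be the $e_0$-component of $W_-$. The periodic holomorphic function $e^{-\ell z/L}w_0$ has winding number zero along both boundary lines. So it has no zeros, and it has a periodic logarithm, whose mean along a horizontal line does not depend on the line. Take the branch with $\arg w_0=\alpha_-$ on $\partial_-$. Then $\arg w_0=\alpha_++\vartheta$ on $\partial_+$ for a constant $\vartheta$, and $\vartheta-2T\ell/L$ is the mean of $\alpha_--\alpha_+$. Thus $\vartheta$ is analytic in $\zeta$, and
\begin{equation}\label{angle}
|\vartheta-2T\ell/L|\le2\arctan\zeta<\pi.
\end{equation}

Since $W_-$ is a positive multiple of $e^{i\vartheta}W_+$, we have $BW_-=\sigma_+W_-=e^{-2i\vartheta}W_-$. The other eigenvalue of $B|_P$ is $e^{2i\vartheta}$, because $B$ is orthogonal. As $\zeta\to\zeta_*$ we have $\ell\to0$, so $\vartheta<\pi$ near $\zeta_*$. Let $\nu_j^2$ be the first point of $(\zeta_*,\infty)$ where $\vartheta=j\pi$. By \eqref{angle} and the asymptotics of $\ell$, the sequence $(\nu_j)$ has offset $1$.
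\end{proof}

\subsection{Null curves in a quadric}

\begin{proposition}\label{pro:quadric}
Either $n=3$, or $n=4$ and $X=\re G$ for an $L$-periodic holomorphic map $G$ such that $\la G,G\ra=-c^2$ is a negative constant.
\end{proposition}
\begin{proof}
Let $r$ be the rank of $B-I$ for generic $\zeta$. By Lemma \ref{lem:zeros}, $r\ge2$. Also, $r$ is even. Indeed, on its generalized $1$-eigenspace $B$ is the exponential of a nilpotent skew map, which has even rank. The complement has even dimension, since $B$ is orthogonal and $\det B=1$.

On $P^\perp$, the rank of $B-I$ is at most $r-2$. So, in a basis adapted to the splitting, every $r\times r$ minor is divisible by $(e^{2i\vartheta}-1)(e^{-2i\vartheta}-1)$. Hence $\Lambda^r(B-I)$ vanishes to second order at $\nu_j^2$, and also at $-\nu_j^2$ by \eqref{parity}. It vanishes to order $2r$ at $\zeta=0$. We apply Lemma \ref{lem:div}(2) with $d=10$ and $\theta=1$, which gives degree at most $22$ in $\nu$. It follows that, for each $z$,
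$$\cP(z,\zeta):=\frac{(1+\zeta^2)^2\,\Lambda^r(B(z,\zeta)-I)}{\zeta^{2r}\prod_j(1-\zeta^2/\nu_j^4)^2}$$
is a non-zero polynomial in $\zeta$ of degree at most $11-2r$. Therefore $r\le4$.

Suppose that $r=2$. Then $\tr(B-I)=2\cos2\vartheta-2$ for $\zeta>\zeta_*$. The even entire function $(1+\zeta^2)^2\tr(B-I)$ has order at most $1/2$ and is $O(\zeta^4)$ on the real axis. By Phragm\'en--Lindel\"of, it is a polynomial. This is impossible, since it has infinitely many zeros and is not identically zero. So $r=4$ and $\deg\cP\le3$.

For generic $\zeta$, the map $B-I$ and its transpose $B^{-1}-I$ have the same four-dimensional image $\cE_\zeta\subset V_\zeta$. Hence $\cP(0,\zeta)=h(\zeta)\Omega\Omega^t$, where $h\not\equiv0$ is a polynomial and $\Omega(0,\zeta)$ is a nowhere zero, decomposable, polynomial $4$-vector that represents $\cE_\zeta$. In this way $\cE_\zeta$ extends continuously to all $\zeta$. It is invariant under $M$. For real $\zeta$ it is also invariant under $\sigma_+$, since $\sigma_+B\sigma_+=B^{-1}$.

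Extend $\Omega$ to all $z$ by solving $\Omega'=\zeta\cA_\Phi\Omega$, where $\cA_\Phi$ acts as a derivation. Then $\Omega(z,\cdot)$ is entire and $\cP=h\,\Omega\Omega^t$ for every $z$. Since $\deg\cP\le3$, we get $\Omega=\Omega_0+\zeta\Omega_1$, with
$$\Omega_0'=0,\qquad\Omega_1'=\cA_\Phi\Omega_0,\qquad\cA_\Phi\Omega_1=0.$$
For $\alpha\in\Lambda^3\C^n$ and $\beta\in\Lambda^4\C^n$, we have $\cA_\Phi(e_0\wedge\alpha)=\Phi\wedge\alpha$ and $\cA_\Phi\beta=-e_0\wedge\iota_\Phi\beta$. If $e_0\wedge\alpha+\beta$ is decomposable and $\alpha,\beta\neq0$, then both are decomposable, and the $3$-plane of $\alpha$ lies in the $4$-plane of $\beta$.

By \eqref{parity}, $\Omega(z,-\zeta)=\pm J\Omega(z,\zeta)$, which leaves the two cases below. At $\zeta=0$, the map $\sigma_+$ is $J$ composed with complex conjugation. So $\cL:=\cE_0\cap\C^n$ is the complexification of a real subspace.

\textbf{Case 1:} $\Omega=e_0\wedge\alpha+\zeta\beta$. Here $\alpha$ is constant and represents $\cL$, while $\beta'=\Phi\wedge\alpha$ and $\iota_\Phi\beta=0$. If $\beta\not\equiv0$, then $\Phi\perp\cL$, against \eqref{full}. So $\beta\equiv0$ and $\Phi\in\cL$. By \eqref{full}, $n=3$.

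\textbf{Case 2:} $\Omega=\beta+\zeta e_0\wedge\alpha$. Now $\beta$ is constant and represents $\cL$, while $\alpha'=-\iota_\Phi\beta$ and $\Phi\wedge\alpha=0$. By \eqref{full}, $\alpha\not\equiv0$. So $\Phi\in\cL$ and $n=4$.

In this second case, the Hodge dual of $\Omega$ is, up to a constant, a solution $e_0+\zeta G(z)$ of \eqref{vec} that spans $\cE_\zeta^\perp$. Thus $G'=\Phi$ and $\la G,\Phi\ra=0$. Invariance of this line under $M$ shows that $G$ is periodic. Since
$$\cR(e_0+\zeta\bar G)=-e_0-\zeta(2X-\bar G)+O(\zeta^2),$$
invariance under $\sigma_+$ gives $\re G=X$ on $\partial_+$, and so on $\cS$.

Write $G=X+iX^*$. By \eqref{bdry}, the equation $\la G,\Phi\ra=0$ reads $\la X^*,X\ra=0$, $\la X^*,{\bf t}\ra=1$ on $\partial_+$. So the constant $\la G,G\ra$ equals $1-|X^*|^2\le0$ there. If it were zero, then $X^*={\bf t}$ and ${\bf t}_s=X^*_s=-X$, which contradicts Lemma \ref{lem:hopf}.
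\end{proof}

\section{The Hill equation and the central curve}\label{sec:hill}

\subsection{Two Hermitian forms}

We identify $\R^4$ with the matrices $\left(\begin{smallmatrix}a&b\\-\bar b&\bar a\end{smallmatrix}\right)$, and $\R^3$ with those of trace zero. Then $\C^4$ is the space of $2\times2$ matrices and $\la A,A\ra=\det A$. We write $\dagger$ for the Hermitian adjoint, and define
$$Z=i\Phi,\ \ N=2iX,\ \ c=1\quad(n=3),\qquad\qquad Z=G^{-1}\Phi,\ \ N=2c^{-2}X^\dagger G\quad(n=4).$$

In both cases $Z$ is nowhere zero, with $\tr Z=\det Z=0$. So $Z\Psi=\det(\xi,\Psi)\,\xi$ for a nowhere zero holomorphic map $\xi:\cS\to\C^2$, with $\xi(z+L)=\pm\xi(z)$. As $Z^2=0$, we have $Z'=i\Phi'$ or $Z'=G^{-1}\Phi'$, respectively. Hence $\det(\xi,\xi')^2=-\det Z'=c^{-2}$. Thus $\lambda:=\det(\xi,\xi')$ is a non-zero real constant, and $\xi''=U\xi$ for an $L$-periodic holomorphic function $U$ on $\cS$. The system
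\begin{equation}\label{spinor}
\Psi'=\tau Z\Psi
\end{equation}
is equivalent, through $\psi=\det(\xi,\Psi)$ and $\lambda\Psi=\psi\xi'-\psi'\xi$, to the Hill equation
\begin{equation}\label{hill}
\psi''=(U-E)\psi,\qquad E=\lambda\tau.
\end{equation}
Let $\cV_E$ be its space of solutions. We define $E_1\le E_2$ by $E_1=E_2=0$ if $n=3$, and by $\{E_1,E_2\}=\{0,-\lambda\}$ if $n=4$. For $\psi\in\cV_E$ and $\tilde\psi\in\cV_{\bar E}$ we set
$$K_\pm(\psi,\tilde\psi):=\tilde\Psi^\dagger(I-\tau N)\Psi,\qquad\text{evaluated at a point of }\partial_\pm.$$

\begin{lemma}\label{lem:K}
$K_\pm$ does not depend on the point of $\partial_\pm$, and so it is invariant under monodromy. For real $E$ it is a Hermitian form on $\cV_E$, and:
\begin{enumerate}
\item If $\psi\not\equiv0$ vanishes at a point of $\partial_\pm$, then $K_\pm(\psi,\psi)>0$.
\item $K_+$ and $K_-$ have the same determinant. They are positive definite for $E\in[E_1,E_2]$.
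\item $K_+-K_-$ vanishes at $E_1$ and $E_2$, and it does so to second order if $E_1=E_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first assertions follow by differentiation from the boundary identities
\begin{equation}\label{N}
N^\dagger=N,\qquad (NZ)^\dagger=-NZ,\qquad N_x=Z+Z^\dagger.
\end{equation}
To check them, note that $NZ$ is a positive multiple of $D:=X^\dagger\Phi=X^\dagger X_x\mp i\rho I$, which is skew-Hermitian. The other two identities are immediate if $n=3$.

If $n=4$, then $Y:=X^\dagger G=I+iX^\dagger X^*$ is Hermitian, because $X\perp X^*$. It has trace $2$ and determinant $-c^2$, so $Y^{-1}=(Y-2I)/c^2$. From $Z=Y^{-1}D$ we get $Z+Z^\dagger=[Y,D]/c^2$. Taking Hermitian parts in $Y_x=D-X^\dagger X_xY$ gives $Y_x=[Y,D]/2$. This proves \eqref{N}.

The skew-Hermitian matrix $NZ$ has kernel $\C\xi$ and image $\C N\xi$. So $\xi^\dagger N\xi=0$, that is,
\begin{equation}\label{xi}
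\xi^\dagger(I-\tau N)\xi=|\xi|^2\qquad\text{on }\partial_\pm.
\end{equation}
This gives (1). On both lines, $\det(I-\tau N)$ equals $1-4\tau^2$ if $n=3$, and $1-4\tau(1+\tau)/c^2$ if $n=4$. Since \eqref{spinor} preserves determinants, (2) follows from this and \eqref{xi}.

If $n=3$, the solutions are $\Psi=(I+i\tau G+O(\tau^2))\Psi_0$, with $G'=\Phi$ and $\re G=X$. So both forms equal $|\Psi_0|^2+O(\tau^2)$. If $n=4$ and $\tau=0$, then $\Psi=\Psi_0$ and both equal $|\Psi_0|^2$. If $n=4$ and $\tau=-1$, then $\Psi=G^{-1}\Psi_0$ and $I+N=Y^2/c^2=G^\dagger G/c^2$, so both equal $|\Psi_0|^2/c^2$. This proves (3).
\end{proof}

For $x\in\R$, let $s_x\in\cV_E$ be the solution with $s_x(x)=0$ and $s_x'(x)=1$. The functions
$$A^\pm(x,E):=(K_+\pm K_-)(s_x,s_x),$$
with the second argument taken at $\bar E$, are entire in $E$ and $L$-periodic in $x$. Write $E=-\nu^2$. At $x\pm iT$ we have the standard bound $|\nu s_x|+|s_x'|=O(e^{T|\im\nu|})$. By \eqref{xi}, the coefficient of $|\psi'|^2$ in $K_\pm$ does not depend on $E$, and the other coefficients are $O(\nu^2)$. Therefore
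\begin{equation}\label{Abound}
A^\pm(x,-\nu^2)=O(|\nu|\,e^{2T|\im\nu|}).
\end{equation}

\subsection{Zeros on the negative axis}

For real $E$, the monodromy of \eqref{hill} has determinant one and preserves $K_+$, so its trace is real. At $E_1$ it is $\pm I$.

For large $\nu>0$, the two Floquet solutions have logarithmic derivatives $\pm\nu+O(1/\nu)$, uniformly on $\cS$. Indeed, along horizontal lines the Riccati equation $q'=\nu^2+U-q^2$ preserves a disk $|q\mp\nu|\le C/\nu$, forwards or backwards respectively, and so has a periodic solution in it.

Hence there is $E_*\le E_1\le0$ such that, for $E<E_*$, the multipliers are $e^{\pm\ell}$ with $\ell>0$. Moreover, $\ell\to0$ as $E\to E_*$, and $\ell=\nu L+O(1/\nu)$ as $\nu\to\infty$.

Let $\varphi_1,\varphi_2$ be the corresponding Floquet solutions. They are null for both forms $K_\pm$, so by Lemma \ref{lem:K} they do not vanish on $\partial_\pm$. Their winding numbers along $\partial_\pm$ are then independent of $E<E_*$, and they are zero for large $\nu$. So we can normalize
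$$\varphi_1=e^{\ell z/L+\phi_1},\qquad\varphi_2=e^{-\ell z/L+\phi_2},$$
where $\phi_1,\phi_2$ are holomorphic, periodic and of mean zero.

\begin{lemma}\label{lem:zeros2}
For $E<E_*$ we have $K_\pm(\varphi_1,\varphi_2)=-R\,e^{i\vartheta_\pm}$, where $R>0$, the functions $\vartheta_\pm$ are continuous, and
\begin{equation}\label{angle2}
|\vartheta_\pm\mp2T\ell/L|<\pi/2.
\end{equation}
\end{lemma}
\begin{proof}
For $p\in\partial_\pm$, the solution $\varphi_2(p)\varphi_1-\varphi_1(p)\varphi_2$ vanishes at $p$. By Lemma \ref{lem:K}(1),
$$\re\big(\overline{\varphi_1(p)}\,\varphi_2(p)\,K_\pm(\varphi_1,\varphi_2)\big)<0.$$
So $-K_\pm(\varphi_1,\varphi_2)$ has an argument $\vartheta_\pm$ that differs by less than $\pi/2$ from $\pm2T\ell/L+\im(\phi_1-\phi_2)(p)$, for all $p\in\partial_\pm$. Averaging in $p$ gives \eqref{angle2}. The two moduli agree by Lemma \ref{lem:K}(2).
\end{proof}

By \eqref{angle2}, $\vartheta_+-\vartheta_-$ differs from $4T\ell/L$ by less than $\pi$. So for each integer $k\ge2$ there is a largest $E^{(k)}<E_*$ at which $\vartheta_+-\vartheta_-=k\pi$, and $E^{(k)}$ decreases with $k$. In the basis $\varphi_1,\varphi_2$ both forms have zero diagonal, so $K_+=(-1)^kK_-$ at $E^{(k)}$. We conclude:
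\begin{enumerate}
\item[i)] $A^-(x,-\nu^2)$ vanishes on the sequence $\sqrt{-E^{(2j)}}$, which has offset $1/2$.
\item[ii)] $A^+(x,-\nu^2)$ vanishes on the sequence $\sqrt{-E^{(2j+1)}}$, which has offset $1$.
\end{enumerate}

\subsection{The central curve is planar}

\begin{lemma}\label{lem:real}
$U$ is real on $\R$. For real $E$, the matrices of $K_+$ and $K_-$ in a basis of solutions that are real on $\R$ are complex conjugate.
\end{lemma}
\begin{proof}
By i), \eqref{Abound} and Lemma \ref{lem:div}, $A^-/\Pi$ has degree at most $3$ in $\nu$, and so at most $1$ in $E$. By Lemma \ref{lem:K}(3), it has two zeros. Thus $A^-\equiv0$.

For real $E$ we can then write $(K_+-K_-)(\psi,\psi)=2\re(a\psi'\bar\psi)+b|\psi|^2$ along $\R$, with $b(x)$ real. This expression is constant in $x$ for every $\psi\in\cV_E$. Differentiating,
$$\re a=0,\qquad a'+b=0,\qquad b'+2\re\big(a(U-E)\big)=0.$$
So $b=0$, $a$ is an imaginary constant, and $a\im U=0$. By Lemma \ref{lem:zeros2} and analyticity, $K_+\ne K_-$ except at isolated values of $E$. Hence $\im U=0$ on $\R$.

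In a real basis, the matrix of $K_+-K_-$ is therefore purely imaginary. Two distinct Hermitian $2\times2$ matrices with the same real part and determinant are conjugate. This proves the second claim for generic $E$, and so for all real $E$.
\end{proof}

From now on we write $\psi^\sharp(z)=\overline{\psi(\bar z)}$, and we regard $\R^3$ as a subspace of $\R^4=\C\times\C$.

\begin{proposition}\label{pro:planar}
After a linear isometry of $\R^4$, there are $\psi_j\in\cV_{E_j}$, $j=1,2$, such that
\begin{equation}\label{cauchy}
X_x=(\psi_1\psi_2,0),\qquad X_y=(0,\bar\psi_1\psi_2)\qquad\text{on }\R.
\end{equation}
Moreover:
\begin{enumerate}
\item $(\arg\psi_j)'>0$ on $\R$, and $\arg\psi_j$ increases by $\pi k_j$ over a period, for a positive integer $k_j$. If $n=4$, then $k_1<k_2$.
\item $|\psi_j(x)|^2$ is a constant multiple of $A^+(x,E_j)$.
\item On $\cS$, $\rho^2$ is a constant multiple of $(|\psi_1|^2+|\psi_1^\sharp|^2)(|\psi_2|^2+|\psi_2^\sharp|^2)$.
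\end{enumerate}
In particular, $X(x,0)$, $x\in[0,L]$, is a closed planar curve of positive curvature and rotation index $(k_1+k_2)/2$.
\end{proposition}
\begin{proof}
We have $\Phi=\chi\det(\xi,\cdot)$, where $\chi=-i\xi$ if $n=3$ and $\chi=G\xi$ if $n=4$. In both cases $\det(\chi,\chi')=-c^2\lambda$. By the end of the proof of Lemma \ref{lem:K}, the components of $\xi$ form a $K_+$-orthogonal basis, with equal norms, of one of $\cV_{E_1},\cV_{E_2}$. The components of $\chi$ form such a basis of the other.

At $E_j$ we have $K_+=K_-$, so $K_+$ is real by Lemma \ref{lem:real}. Thus $\cV_{E_j}$ has an orthonormal basis of the form $\{\psi,\psi^\sharp\}$. After a rotation $X\mapsto g_1Xg_2^{-1}$, $g_i\in SU(2)$, we get
$$\xi=\epsilon_1(\psi,\psi^\sharp)^t,\qquad\chi=\epsilon_2(\tilde\psi,\tilde\psi^\sharp)^t,\qquad|\epsilon_i|=1.$$
The Wronskians of $\xi$ and $\chi$ are real and non-zero, so $\epsilon_i^2=\pm i$ and $(\epsilon_1\epsilon_2)^4=1$. On $\R$,
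$$\Phi=\epsilon_1\epsilon_2\left[\begin{pmatrix}0&b\\-\bar b&0\end{pmatrix}+i\begin{pmatrix}a&0\\0&\bar a\end{pmatrix}\right],\qquad b=\psi\tilde\psi,\quad a=i\bar\psi\tilde\psi.$$
Up to order and sign, these two matrices are $X_x$ and $X_y$. Replacing $\psi$ by $\psi^\sharp$ if necessary, we obtain \eqref{cauchy} and (3). Item (2) holds because $s_x$ is a fixed multiple of $\overline{\psi_j(x)}\psi_j-\psi_j(x)\psi_j^\sharp$.

Let $\omega_j=(\arg\psi_j)'$. The Wronskian shows that $|\psi_j|^2\omega_j$ is a non-zero constant. By \eqref{cauchy},
$$1=\la\Phi',\Phi'\ra=|X_{xx}|^2-|X_{xy}|^2=4\rho^2\omega_1\omega_2\quad\text{on }\R.$$
After conjugating both factors of $\C\times\C$ if needed, we have $\omega_j>0$. Since $\psi_j(x+L)=\pm\psi_j(x)$, the number $k_j$ is an integer. Every non-zero real solution at $E_j$ has exactly $k_j$ zeros per period. So, by Sturm comparison, $E_1<E_2$ implies $k_1<k_2$.
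\end{proof}

\section{Reduction to Wente's elliptic family}\label{sec:wente}

\begin{proposition}\label{pro:wente}
Assume that $k_1=1$. Then either $|\psi_1|$ and $|\psi_2|$ are constant on $\R$, or the following holds after a translation in $x$. There is a rectangular lattice $\varpi\Z+2ip\Z$, with $\varpi>0$ and $p>T$, and a function $\mu(z)=\mu_0-\wp(z-ip)$ with $\mu>E_2$ on $\R$, such that $U+2\mu$ is constant and
\begin{equation}\label{ell}
\frac{\psi_j'}{\psi_j}=\frac{\mu'/2+ia_j}{\mu-E_j},\qquad a_j>0,\quad j=1,2.
\end{equation}
\end{proposition}
\begin{proof}
By ii), \eqref{Abound} and Lemma \ref{lem:div},
$$Q(x,E):=A^+(x,E)\Big/\prod_{j\ge1}\big(1-E/E^{(2j+1)}\big)$$
is a real polynomial in $E$ of degree at most $2$. As a function of $x$, it is $L$-periodic. It is also a linear combination of products of two solutions of \eqref{hill}; equivalently,
\begin{equation}\label{third}
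Q'''=4(U-E)Q'+2U'Q.
\end{equation}

\emph{Claim: if $E<E_1$ and $Q(x_0,E)=0$, then $Q(\cdot,E)\equiv0$.} Otherwise $Q=s_{x_0}\phi$, for a non-zero real solution $\phi$. Since $k_1=1$, consecutive zeros of real solutions at $E_1$ are at distance $L$. By Sturm comparison, $s_{x_0}(x_0+L)\ne0$. So $\phi(x_0+L)=0$, and the Wronskian $w=s_{x_0}\phi'-s_{x_0}'\phi$ is non-zero. Then $Q'(x_0)=-w$ and $Q'(x_0+L)=w$, which contradicts periodicity.

The product in the definition of $Q$ is positive for $E\ge E^{(2)}$. So $Q>0$ on $[E_1,E_2]$, by Lemma \ref{lem:K}. By Lemma \ref{lem:real} and \eqref{angle2}, the solutions $\varphi_1,\varphi_2$ are positive on $\R$ and $\vartheta_-=-\vartheta_+$. At $E^{(2)}$ we thus have $\vartheta_\pm=\pm\pi$ and $K_\pm(\varphi_1,\varphi_2)=R>0$. As $s_x$ is a real multiple of $\varphi_2(x)\varphi_1-\varphi_1(x)\varphi_2$, we get $Q(x,E^{(2)})<0$.

Therefore $Q(0,\cdot)$ has a root $E_0<E_1$. By the Claim,
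$$Q=(E-E_0)\big(a(x)E+b(x)\big).$$
Comparing powers of $E$ in \eqref{third}, we find
$$a'=0,\qquad 2b'=aU',\qquad b'''=4Ub'+2U'b.$$
If $b$ is constant, so are $|\psi_1|$ and $|\psi_2|$, by Proposition \ref{pro:planar}(2).

Otherwise $a\ne0$, the function $\mu:=-b/a$ is not constant, and $U+2\mu$ is constant. We have $Q(x,\mu(x))=0$. So the Claim shows that $E_0$ is the only possible value of $\mu$ below $E_1$, and by continuity $\mu\ge E_1$. Since $Q>0$ on $[E_1,E_2]$, in fact $\mu>E_2$.

The third equation integrates to $\mu'^2=-4\mu^3+c_2\mu^2+c_1\mu+c_0$, with real coefficients. As $\mu$ is real, periodic and not constant, this cubic has three distinct real roots. So $\mu$ has the stated form, and $p>T$ because $U$ has no poles in $\cS$. Finally, $|\psi_j|^2$ is a positive multiple of $\mu-E_j$, and $|\psi_j|^2(\arg\psi_j)'$ is a positive constant. This gives \eqref{ell}.
\end{proof}

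\begin{remark}
\emph{The two components of the Gauss map of $X$ are $g_j=\psi_j/\psi_j^\sharp$, and \eqref{ell} says that $g_j/g_j'$ is an affine function of $\wp$. These are the Weierstrass data of the minimal surfaces in $\R^3$ with spherical curvature lines, which solve Wente's overdetermined equation $2\omega_y=\alpha(y)e^\omega+\beta(y)e^{-\omega}$; see \cite{W} and \cite[Section 2]{FHM}. So the ansatz of \cite{CFM,FHM} holds for each component. Below we only use \eqref{ell}.}
\end{remark}

\section{The period map}\label{sec:period}

In this section we assume the second alternative of Proposition \ref{pro:wente}. Write $X=(f,g)\in\C\times\C$ and $\gamma(x)=f(x,0)$, so that $\gamma'=\psi_1\psi_2$. By \eqref{ell}, the curvature of $\gamma$ is a function of $\mu$ with negative derivative. Hence its minimal period is $\varpi$, and the vertices of $\gamma$ are the points $x\in\frac{\varpi}{2}\Z$. The next definition follows \cite{CFM}.

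\begin{definition}
The period of $X$ is $\Theta:=\frac1\pi\int_0^{\varpi/2}(\arg\gamma')'\,dx$.
\end{definition}

Let $\kappa>0$ be the mean value of $(\arg\gamma')'$, and put $\eta=2\pi/\varpi$. Since $\mu$ is even, $\Theta=\kappa/\eta$.

\begin{lemma}\label{lem:fourier}
Assume that $\Theta\notin\Z$, and let $q_j=\kappa+j\eta$. There are $C\ne0$ and $\delta\in(0,\kappa p)$ such that
\begin{equation}\label{fourier}
f(x,y)=C\sum_{j\in\Z}\frac{\cosh(q_jy)\,e^{iq_jx}}{\sinh(q_jp-\delta)}\qquad\text{on }\cS.
\end{equation}
\end{lemma}
\begin{proof}
At a pole $z_0$ of $\mu$, \eqref{ell} gives $\psi_j'/\psi_j=-1/(z-z_0)+O(z-z_0)$. Elsewhere \eqref{hill} is regular. So $\psi_j$ is meromorphic on $\C$, and $\psi_1\psi_2$ has double poles without residue at the poles of $\mu$. Thus $\gamma$ extends meromorphically, with simple poles exactly at those points, and $f=\frac12(\gamma(z)+\gamma(\bar z))$ by \eqref{cauchy}.

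For a rectangular lattice we have $\mu(iy)\ge\mu(0)=\max_\R\mu$. Near the imaginary axis, $\psi_j$ is a constant multiple of $\sqrt{\mu-E_j}\,\exp\big(i\int a_j(\mu-E_j)^{-1}dz\big)$, and the square root changes sign across each pole. Therefore
$$\psi_j(z+2ip)=-e^{-2\delta_j}\psi_j(z),\qquad 0<\delta_j:=\int_0^p\frac{a_j\,dy}{\mu(iy)-E_j}<\frac p\varpi\int_0^\varpi\frac{a_j\,dx}{\mu(x)-E_j}.$$
So $\delta:=\delta_1+\delta_2$ lies in $(0,\kappa p)$. The function $\gamma'$ has multipliers $e^{i\kappa\varpi}$ and $e^{-2\delta}$ under the translations by $\varpi$ and $2ip$.

We check that $\gamma$ has the same multipliers. By Proposition \ref{pro:planar}(3), $\rho$ is $\varpi$-periodic. Since $f=f_y/\rho$ on $\partial_+$, the constant $\gamma(z+\varpi)-e^{i\kappa\varpi}\gamma(z)$ vanishes. The constant $\gamma(z+2ip)-e^{-2\delta}\gamma(z)$ then has multiplier $e^{i\kappa\varpi}\ne1$, so it vanishes too.

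Hence $\gamma=\sum\gamma_je^{iq_jz}$ for $|y|<p$. Apply the residue theorem to $\gamma e^{-iq_jz}$ on the rectangle $|x|\le\varpi/2$, $0\le y\le2p$. We obtain
$$\varpi\gamma_j\,(1-e^{2q_jp-2\delta})=2\pi i\,e^{q_jp}\,{\rm Res}_{ip}\,\gamma,$$
which gives \eqref{fourier}.
\end{proof}

\begin{theorem}\label{th:period}
$\Theta>1/2$.
\end{theorem}
\begin{proof}
Assume that $2\kappa\le\eta$. By \eqref{fb}, $\bar ff_y-f\bar f_y=0$ on $\partial_+$. We compute the coefficient of $e^{i\eta x}$ in this identity from \eqref{fourier}. Put
$$t_j=q_j+q_{j+1}=2\kappa+(2j+1)\eta,\qquad h(t)=\eta\sinh(tT)+t\sinh(\eta T).$$
The addition formulas give
\begin{equation}\label{sum}
\sum_{j\in\Z}b_j=0,\qquad b_j:=\frac{h(t_j)}{\cosh(t_jp-2\delta)-\cosh(\eta p)}.
\end{equation}
The series converges absolutely, because $T<p$.

We have $t_{-1}\le0$, and the denominator of $b_{-1}$ equals $2\sinh(q_{-1}p-\delta)\sinh(\kappa p-\delta)<0$. So $b_{-1}\ge0$. To handle the other terms, consider
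$$H(t):=\frac{h(t)}{\sinh(tp)}\cdot\frac{\sinh(tp)}{\cosh(tp)-\cosh(\eta p)},\qquad t>\eta.$$
Both factors are positive and decreasing, the first one because $T<p$. Let $j\ge0$. Since $0<\delta<\kappa p$, we have $\eta p<t_jp-2\delta<t_jp$, and so $b_j>H(t_j)$. Moreover, $t_j^*:=-t_{-2-j}=t_j+2(\eta-2\kappa)\ge t_j$. Hence
$$b_{-2-j}=\frac{-h(t_j^*)}{\cosh(t_j^*p+2\delta)-\cosh(\eta p)}>-H(t_j^*)\ge-H(t_j).$$
Thus $b_j+b_{-2-j}>0$ for all $j\ge0$, which contradicts \eqref{sum}.
\end{proof}

\section{Uniqueness of the critical catenoid and the critical M\"obius band}\label{sec:proof}

Theorem \ref{th:1} is a special case of Theorem \ref{th:2}, which we now prove.

Assume that the immersion is injective on the core. By Proposition \ref{pro:planar}, $\gamma(x)=f(x,0)$ is then a simple closed planar curve of positive curvature. Its period is $L_0=L$ for an annulus and $L_0=L/2$ for a M\"obius band, and its rotation index over this period is one.

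For an annulus, this gives $k_1=k_2=1$. For a M\"obius band, it gives $k_1+k_2=4$. In that case $n=4$, by Remark \ref{rem:toro} and Proposition \ref{pro:quadric}, so $k_1<k_2$ and $(k_1,k_2)=(1,3)$. In both cases Proposition \ref{pro:wente} applies.

Suppose that its second alternative holds. The curvature of $\gamma$ has minimal period $\varpi$, so $L_0=m\varpi$ for a positive integer $m$, and $\gamma$ has exactly $2m$ vertices. By the four vertex theorem, $m\ge2$. The total turning of $\gamma$ is $2\pi$, so $\Theta=1/m\le1/2$. This contradicts Theorem \ref{th:period}.

Therefore $|\psi_j|$ is constant on $\R$, and so is $(\arg\psi_j)'$. Rescale $z$ so that $L=2\pi$; then $\psi_j$ is a multiple of $e^{ik_jx/2}$. The Cauchy data \eqref{cauchy} determine the harmonic map $X$ up to a translation. After rotating the two factors of $\C\times\C$, we obtain
$$X=a\,(\cosh y\,e^{ix},\,y)+X_0\qquad\text{or}\qquad X=a\,(\cosh2y\,e^{2ix},\,2\sinh y\,e^{ix})+X_0,$$
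respectively, with $a>0$. Here $\rho$ takes the same constant value on $\partial_+$ and $\partial_-$. Averaging $X=\pm X_y/\rho$ over both boundary circles gives $X_0=0$. Then \eqref{fb} becomes the equation for $T$ in \eqref{cat} or \eqref{mob}, which has a unique positive root, and $|X|=1$ determines $a$. This completes the proof. \qed

\appendix

\section{Proof of Lemma \ref{lem:div}}\label{app}

Let $m_R(F)$ denote the mean of $\log|F|$ on the circle $|\nu|=R$, and put $t=2TR/\pi$. The offset condition gives $\log\nu_j\le\log\frac{\pi(j+\theta)}{2T}+O(j^{-2})$. By the formulas of Jensen and Stirling,
$$m_R(\Pi)=2\sum_j\log^+\frac R{\nu_j}\ \ge\ 2\sum_j\log^+\frac t{j+\theta}-O(1)=\frac{4TR}\pi-(1+2\theta)\log R-O(1).$$
The same bound holds for $\Pi(i\nu)$.

Let $k=1$ in case (1) and $k=4$ in case (2), and let $F_0$ be the quotient in the statement. We may assume $F_0\not\equiv0$. The means of $|\re\nu|$ and $|\im\nu|$ on the circle are both $2R/\pi$. So $m_R(F)\le4kTR/\pi+d\log R+O(1)$, and
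$$m_R(F_0)\le\big(d+k(1+2\theta)\big)\log R+O(1).$$
By Jensen's formula, $F_0$ has at most $d+k(1+2\theta)$ zeros. Since $\nu_j\ge j/C$, the product $\Pi$ has order at most one, and hence so does $F_0$. By Hadamard's theorem, $F_0$ is a polynomial times $e^{a\nu}$. As $F_0$ is even, $a=0$. \qed

\begin{thebibliography}{CFM2}

\bibitem[B]{B} S. Brendle, Embedded minimal tori in $S^3$ and the Lawson conjecture, \emph{Acta Math.} 211 (2013).

\bibitem[CFM]{CFM} A. Cerezo, I. Fern\'andez, P. Mira, Free boundary CMC annuli in spherical and hyperbolic balls, arXiv:2403.04595.

\bibitem[CFM2]{CFM2} A. Cerezo, I. Fern\'andez, P. Mira, On the classification of Serrin planar domains, arXiv:2601.09649.

\bibitem[CG]{CG} O. Chodosh, M. Gianocca, preprint (2026), Theorem 1.1 and Corollary 1.2, as cited in \cite{Spin}.

\bibitem[FHM]{FHM} I. Fern\'andez, L. Hauswirth, P. Mira, Free boundary minimal annuli immersed in the unit ball, \emph{Arch. Ration. Mech. Anal.} 247 (2023); arXiv:2208.14998.

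\bibitem[FL]{FL} A. Fraser, M. Li, Compactness of the space of embedded minimal surfaces with free boundary in three-manifolds with nonnegative Ricci curvature and convex boundary, \emph{J. Differential Geom.} 96 (2014).

\bibitem[FSa]{FSa} A. Fraser, P. Sargent, Existence and classification of $\Sp^1$-invariant free boundary minimal annuli and M\"obius bands in $\B^n$, \emph{J. Geom. Anal.} 31 (2021).

\bibitem[FS1]{FS1} A. Fraser, R. Schoen, Uniqueness theorems for free boundary minimal disks in space forms, \emph{Int. Math. Res. Not.} (2015).

\bibitem[FS2]{FS2} A. Fraser, R. Schoen, Sharp eigenvalue bounds and minimal surfaces in the ball, \emph{Invent. Math.} 203 (2016).

\bibitem[Ho]{Ho} H. Hochstadt, On the determination of a Hill's equation from its spectrum, \emph{Arch. Ration. Mech. Anal.} 19 (1965).

\bibitem[KS]{KS} M. Kilian, G. Smith, On the elliptic sinh-Gordon equation with integrable boundary conditions, \emph{Nonlinearity} 34 (2021).

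\bibitem[Mc]{Mc} P. McGrath, A characterization of the critical catenoid, \emph{Indiana Univ. Math. J.} 67 (2018).

\bibitem[MPR]{MPR} W. H. Meeks, J. P\'erez, A. Ros, Properly embedded minimal planar domains, \emph{Ann. of Math.} 181 (2015).

\bibitem[Nit]{Nit} J. C. C. Nitsche, Stationary partitioning of convex bodies, \emph{Arch. Ration. Mech. Anal.} 89 (1985).

\bibitem[PZ]{PZ} D. Parise, J. J. Zhu, Uniqueness of free boundary minimal annuli, arXiv:2609.17512.

\bibitem[Sk]{Sk} E. K. Sklyanin, Boundary conditions for integrable equations, \emph{Funct. Anal. Appl.} 21 (1987).

\bibitem[Sp]{Spin} A spinorial proof of rigidity for free boundary minimal annuli, arXiv:2612.35483.

\bibitem[To]{To} C. A. Toro Cardona, Non-existence of free boundary minimal M\"obius bands in the unit three-ball, preprint (2024).

\bibitem[UY]{UY} M. Umehara, K. Yamada, A parametrization of the Weierstrass formulae and perturbation of complete minimal surfaces in $\R^3$ into the hyperbolic $3$-space, \emph{J. Reine Angew. Math.} 432 (1992).

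\bibitem[W]{W} H. C. Wente, Constant mean curvature immersions of Enneper type, \emph{Mem. Amer. Math. Soc.} 100 (1992).

\end{thebibliography}

\end{document}
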